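\documentclass{amsart}
\usepackage{amssymb}
\usepackage{latexsym}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Kc}{{\mathcal K}}
\newcommand{\Tc}{{\mathcal T}}
\newcommand{\Uc}{{\mathcal U}}
\newcommand{\Pc}{{\mathcal P}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\renewcommand\qedsymbol{$\Box$}

\begin{document}
\title[Cyclic zonotopes and signotopes]{Tilings of cyclic zonotopes. A variational principle and the growth constant of signotopes in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
2020 AMS Subject Classification: 52C40, 52C22, 05A16, 82B20

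\begin{abstract}
We study the number $s_r(n)$ of signotopes of rank $r$ on $n$ elements, that is, the size of the higher Bruhat order $B(n,r-1)$. We show that $n^{1-r}\log s_r(n)$ converges for every $r\geq 3$. This is deduced from a variational principle for tilings of cyclic zonotopes by parallelotopes, valid in arbitrary dimension and codimension. The tilings are glued with the help of totally positive matrices.
\end{abstract}

\section{Introduction}
Manin and Schechtman introduced the higher Bruhat orders $B(n,d)$ as higher analogues of the symmetric group \cite{MS}. Their elements can be described as sign maps on $(d+1)$-sets, called signotopes of rank $r=d+1$ \cite{Z,FW}, or as tilings of the $d$-dimensional cyclic zonotope with $n$ generators \cite{Z,T,DKK}. For $r=3$ they are the simple arrangements of $n$ pseudolines.

The number $s_r(n)$ of signotopes has been estimated many times. For $r=3$, a line of work starting with Knuth \cite{K,F,FV} has placed $n^{-2}\log_2 s_3(n)$ between $0.2721$ \cite{CDFS} and $0.6496$ \cite{Da} for large $n$. For general $r$, Balko \cite{B} proved that $\log s_r(n)$ lies between two positive multiples of $n^{r-1}$. These bounds leave the following question open.

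\begin{itemize}
\item[(Q)] Does $n^{1-r}\log s_r(n)$ converge for every fixed rank $r\geq 3$?
\end{itemize}
Theorem \ref{growth} in Section \ref{Application} shows that it does. The main ingredient is Theorem \ref{main}, a variational principle for tilings of a large cyclic zonotope in $\RR^d$ with a fixed number $m$ of edge directions.

For $(d,m)=(2,3)$ this principle is due to Cohn, Kenyon and Propp \cite{CKP}, and we follow their general scheme of counting in almost flat windows. If $m=d+1$, a tiling has a scalar height function. Variational principles for such models in any dimension can be found in \cite{L,LT}. For larger $m$, variational formulas have been used on physical grounds in the theory of random tiling quasicrystals \cite{H,De}, also in the planar limit $m\to\infty$ \cite{WDMB}. The obstacle to a proof is the gluing of tilings. The height function is vector valued and obeys a nonconvex constraint, so one cannot take maxima and minima. In the plane, tileability is decided by pairwise crossings of lines \cite{Ke}. Our main concern is the case $d\geq 3$, that is, $r\geq 4$, where this criterion is not available.

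We regard a tiling as a surface in $\RR^m$ whose chords have at most $d-1$ sign changes. For the vertices, this is the separation property studied in \cite{DKK,GP}. It makes sense for arbitrary subsets of $\RR^m$, and this has two benefits. The property survives monotone changes of the individual coordinates, which allows us to glue two almost flat surfaces with a small error. Moreover, a totally positive matrix makes the property strict, and so it removes all the errors at once. The second effect is classical \cite{P}. It also underlies the contracting flow on the nonnegative Grassmannian in \cite{GKL}.

Section \ref{Preliminaries} introduces these surfaces and relates them to tilings and signotopes. The variational principle is proved in Section \ref{Main}, and Section \ref{Specializing} derives from it the entropy and the large deviations for fixed $m$. In Section \ref{Application} we let $m$ grow and answer (Q). An appendix explains how a surface is rounded to a signotope.

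\section{Preliminaries}\label{Preliminaries}
This section sets up the notation and collects the elementary geometry that we need.

Fix integers $2\leq d<m$ and real nodes $t_1<\dots<t_m$. Define the linear map $\pi:\RR^m\to\RR^d$ and the cyclic zonotope $Z$ by
$$
\pi e_i=(1,t_i,\dots,t_i^{d-1}),\qquad Z=\pi([0,1]^m).
$$
We write $[m]=\{1,\dots,m\}$ and $\one=(1,\dots,1)$. The symbol $|\cdot|$ denotes the maximum norm of a vector, the volume of a region, or the size of a finite set. Constants $C$ depend only on $\pi$ and may change from line to line.

For a real vector $x$, let $\var(x)$ be its number of sign changes after the zeros are deleted. Let $\var^+(x)$ be the largest number of sign changes that can be produced by assigning signs to the zeros. The cone
$$
\Kc=\{x:\var(x)\leq d-1\}
$$
is closed, and it contains the open set $\{x:\var^+(x)\leq d-1\}$. A set is \emph{separated} if all differences of its points belong to $\Kc$. Applying a nondecreasing function to each coordinate maps separated sets to separated sets.

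A matrix is \emph{totally positive} if all its minors are positive. We use two standard facts \cite[Chapters 3 and 4]{P}. The matrix $(e^{-\lambda(a_j-b_i)^2})_{j,i}$ is totally positive if $\lambda>0$ and the sequences $(a_j)$, $(b_i)$ are strictly increasing. If $G$ is a totally positive $n\times m$ matrix with $n\geq m$, then
\begin{equation}\label{diminish}
\var^+(Gx)\leq \var(x)\qquad\mbox{for all } x\neq 0.
\end{equation}

\begin{prop}\label{cone}
{\rm (a)} There is $\Lambda\geq 1$ such that $|x|\leq\Lambda|\pi x|$ for all $x\in\Kc$, and such that every nonzero $x\in\ker\pi$ has $d+1$ entries of alternating sign and of modulus at least $|x|/\Lambda$.\\
{\rm (b)} If $x\notin\Kc$, then $\pi Dx=0$ for some positive diagonal matrix $D$.\\
{\rm (c)} Let $0\neq\xi\in\RR^d$. If $x_i$ has the sign of $(\pi^T\xi)_i$ whenever the latter is nonzero, then $x\in\Kc$.
\end{prop}
\begin{proof}
The vectors $\pi^T\xi$ are the vectors $(q(t_i))_i$ with $q$ a polynomial of degree less than $d$.

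(a) For $0\neq x\in\Kc$, some such $q$ has the sign of $x_i$ at $t_i$ whenever $x_i\neq0$. Then $\sum q(t_i)x_i>0$, so $\pi x\neq0$. Both claims follow by compactness.

(b) Let $x$ alternate on a set $J$ of $d+1$ indices. Some nonzero $y\in\ker\pi$ is supported on $J$. By (a) it alternates, so we may assume that it has the signs of $x$ on $J$. Choose $c$ supported on $J$ with $\pi c=-\pi x$. For small $\epsilon>0$, the vector $y+\epsilon(x+c)\in\ker\pi$ has the same signs and zeros as $x$.

(c) Otherwise, take $J$ and $y$ as in (b). Then $0=\langle\pi^T\xi,y\rangle$ is a sum of nonnegative terms. Hence a nonzero polynomial of degree less than $d$ has $d+1$ zeros, which is absurd.
\end{proof}

A \emph{lattice cube} is a closed face, of any dimension, of the unit cubical grid in $\RR^m$.

\begin{definition}
{\rm (a)} A sheet is a map $u:\RR^d\to\RR^m$ with $\pi u={\rm id}$ and separated image. We identify a sheet with its image. A linear sheet is called a slope.\\
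{\rm (b)} A shape is a map $u:Z\to[0,1]^m$ with $\pi u={\rm id}$ and separated image. The set of shapes, with the uniform metric, is denoted by $\Uc$.\\
{\rm (c)} A tiling of size $N$ is a union $T\subset[0,N]^m$ of lattice $d$-cubes which $\pi$ maps bijectively onto $NZ$. The inverse map is denoted by $u_T$, and the set of these tilings by $\Tc_N$.
\end{definition}

Part (c) is the usual lifted description of face-to-face tilings of $NZ$ by parallelotopes spanned by the vectors $\pi e_i$. By Proposition \ref{cone}(a), a separated set which $\pi$ maps onto $\RR^d$ is a sheet. Sheets and shapes are $\Lambda$-Lipschitz, their derivatives are slopes wherever they exist, and $\Uc$ is compact.

\begin{prop}\label{extend}
Every shape extends to a sheet.
\end{prop}
\begin{proof}
Add to $u(Z)$ all points $\pi^T\xi+y$, where $\xi\neq0$ and $y$ maximizes $\langle\pi^T\xi,\cdot\rangle$ on $[0,1]^m$. Assign the parameter $\xi=0$ to the points of $u(Z)$. If two points have parameters $\xi\neq\xi'$, their difference lies in $\Kc$ by Proposition \ref{cone}(c), applied to $\xi-\xi'$. If $\xi=\xi'\neq0$, the difference has at most $d-1$ nonzero entries. So the enlarged set is separated.

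Given $z\notin Z$, let $\pi y$ with $y\in[0,1]^m$ be the point of $Z$ nearest to $z$ for the quadratic form $(\pi\pi^T)^{-1}$. Put $\xi=(\pi\pi^T)^{-1}(z-\pi y)$. Then $y$ maximizes $\langle\pi^T\xi,\cdot\rangle$, and $\pi(\pi^T\xi+y)=z$.
\end{proof}

For an index set $R$ and $j\notin R$, let $p_R(j)$ be the number of elements of $R$ larger than $j$. If $|R|=d-1$, the functional
$$
\varphi_R(x)=\sum_j x_j\prod_{i\in R}(t_j-t_i)
$$
factors through $\pi$, and its $j$-th coefficient has the sign $(-1)^{p_R(j)}$ for $j\notin R$. It is constant on each lattice $(d-1)$-cube $F$ with direction set $R$. We call $F$ \emph{extremal} if this constant is the minimum or the maximum of $\varphi_R$ on $[0,N]^m$. A set of lattice $d$-cubes in $[0,N]^m$ is \emph{balanced} if every nonextremal $F$ is a face of equally many members on the side of larger $\varphi_R$ and on the side of smaller $\varphi_R$.

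\begin{prop}\label{balanced}
The tilings of size $N$ are exactly the unions of balanced sets of cubes whose projections have total volume $|NZ|$. Every tiling is separated.
\end{prop}
\begin{proof}
For a tiling $T$, the map $\pi|_T$ is a homeomorphism. So a nonextremal face in $T$ has exactly one cube on each side, and the volumes add up to $|NZ|$.

Now consider any balanced set with this total volume, and let $D$ be a positive diagonal matrix. Sides and extremality depend only on the signs of the coefficients of $\varphi_R$, so they are the same for $\pi D$ as for $\pi$. Hence the images of the cubes under $\pi D$ cover almost every point of $\pi D([0,N]^m)$ the same number of times. This integer is a ratio of volumes which is continuous in $D$. It is therefore always $1$.

Suppose that two points of the union have a difference outside $\Kc$. Since $\Kc$ is closed, we may take them in the relative interiors of two cubes, and these cubes are distinct. By Proposition \ref{cone}(b), their images under some $\pi D$ overlap in an open set, a contradiction. So the union is separated, and $\pi$ is injective on it. Its projection is closed and has full measure in $NZ$, so it equals $NZ$.
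\end{proof}

In particular, $\hat u_T(z)=u_T(Nz)/N$ is a shape for $T\in\Tc_N$, and $u_T$ extends to a sheet.

Let $x,x'$ be points of two lattice cubes. In each coordinate, round the larger entry up and the smaller entry down, breaking ties arbitrarily. We call this \emph{rounding apart}. It gives vertices $v,v'$ of the two cubes such that $v_i-v_i'$ has the sign of $x_i-x_i'$ whenever the latter is nonzero, and
\begin{equation}\label{apart}
|x_i-x'_i|\leq|v_i-v'_i|\leq|x_i-x'_i|+2 .
\end{equation}

\begin{prop}\label{vertices}
Let $T\in\Tc_N$ and let $X\subset[0,N]^m$ be a lattice cube. If $v-v'\in\Kc$ for all vertices $v$ of $X$ and $v'$ of $T$, then $X\subset T$. Hence a tiling of size $N$ which contains all vertices of $T$ equals $T$.
\end{prop}
\begin{proof}
Let $x\in X$ and $x'=u_T(\pi x)$. If $x\neq x'$, then $x-x'\notin\Kc$, and rounding apart contradicts the hypothesis.
\end{proof}

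We turn to signotopes. Set braces around single elements are omitted.

\begin{definition}
A signotope of rank $d+1$ on $[n]$ is a map $\sigma$ from the $(d+1)$-subsets of $[n]$ to $\{0,1\}$ such that $k\mapsto\sigma(K\setminus k)$ is monotone on every $(d+2)$-subset $K$. Their number is $s_{d+1}(n)$.
\end{definition}

By \cite[Theorem 4.1]{Z} (see also \cite{FW}), every signotope has an \emph{admissible order}. This is a linear order $\prec$ on the $d$-subsets of $[n]$ such that, for all $(d+1)$-sets $J$ and all $i<j$ in $J$,
\begin{equation}\label{order}
J\setminus i\prec J\setminus j\quad\Longleftrightarrow\quad\sigma(J)=1 .
\end{equation}
For a $d$-set $I$, let $T_\sigma(I)$ be the face of $[0,1]^n$ with direction set $I$ given by
$$
x_j\equiv p_I(j)+\sigma(I\cup j)\pmod 2\qquad(j\notin I).
$$
Let $T_\sigma$ be the union of these faces (cf.~\cite{T}). For $n=mN$, put $\beta(j)=\lceil j/N\rceil$ and define $\kappa:\RR^n\to\RR^m$ by $\kappa e_j=e_{\beta(j)}$.

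\begin{prop}\label{contract}
Let $\sigma$ be a signotope on $[n]$, where $n=mN$. Then $T_\sigma\subset\RR^n$ is a tiling of size one for every choice of $n$ nodes, and $\kappa(T_\sigma)\in\Tc_N$.
\end{prop}
\begin{proof}
For a $(d-1)$-set $R$ and an initial segment $U$ of $\prec$, let $F_U(R)$ be the face of $[0,1]^n$ with direction set $R$ given by
\begin{equation}\label{facet}
x_j\equiv p_R(j)+1_{\{R\cup j\in U\}}\pmod 2\qquad (j\notin R).
\end{equation}
Let $I=R\cup i$, and let $U$ consist of the predecessors of $I$. For $j\notin I$, (\ref{order}) gives $1_{\{R\cup j\in U\}}\equiv\sigma(I\cup j)+1_{\{i>j\}}$, while $p_I(j)=p_R(j)+1_{\{i>j\}}$. Thus $T_\sigma(I)$ extends from $F_U(R)$ in the direction $(-1)^{p_R(i)}e_i$ and ends at $F_{U\cup\{I\}}(R)$. Hence the cubes $T_\sigma(I)$ with $I\supset R$ form a chain along which $\varphi_R$ increases from its minimum to its maximum. So the set of cubes is balanced. The volume of a zonotope is the sum of the volumes of the parallelotopes spanned by $d$ of its generators \cite{S}. Proposition \ref{balanced} now gives the first claim.

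Since $\var(\kappa x)\leq\var(x)$, the set $\kappa(T_\sigma)$ is separated. The map $\pi\kappa$ is the limit, as $\epsilon\downarrow0$, of the projections with nodes $t_{\beta(j)}+j\epsilon$. By compactness, $\pi\kappa(T_\sigma)=\pi\kappa([0,1]^n)=NZ$. Each $\kappa(T_\sigma(I))$ is a lattice $d$-cube or has smaller dimension. The projections of the former already cover $NZ$, so by injectivity their union is $\kappa(T_\sigma)$.
\end{proof}

Conversely, any sheet can be rounded to a tiling. Below, $\lceil\cdot\rceil$ acts on each coordinate.

\begin{prop}\label{round}
Let $Y\subset(-1,N)^m$ be a finite subset of a sheet, and assume that no point of $Y$ has an integer coordinate. Then there is a signotope $\sigma$ on $[mN]$ with $\lceil y\rceil\in\kappa(T_\sigma)$ for all $y\in Y$.
\end{prop}
The proof is given in Appendix \ref{Rounding}.

\section{The Main Theorem}\label{Main}
In this section we count the tilings which are close to a given shape. We first define the local entropy, and then we prove the two propositions on gluing.

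A \emph{window} of radius $L$ is a translate $W$ of $[-L,L]^d$. The concentric window of radius $(1-\epsilon)L$ is denoted by $W^\epsilon$. Let $T\in\Tc_N$ and $W\subset NZ$. The \emph{patch} of $T$ over $W$ is the set of vertices of those cubes of $T$ whose projection meets $W$. Patches, and also the full vertex set of $T$, are connected in the nearest neighbor graph of $\ZZ^m$. Distinct vertices have projections at distance at least $1/\Lambda$. So the number of vertices over a region is at most $C$ times the volume of its $1$-neighborhood.

\begin{lemma}\label{code}
Let $S\subset\ZZ^m$ be given. A connected set $S'\subset\ZZ^m$ with at most $k$ points can be reconstructed from one of its points and a binary word of length $2mk$ with at most $|S\triangle S'|$ ones.
\end{lemma}
\begin{proof}
Explore $S'$ from the given point by breadth-first search, testing each lattice point at most once. For each test, record whether membership in $S'$ differs from membership in $S$. Pad the record with zeros.
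\end{proof}

For $0<\epsilon<1$, there are at most $\epsilon^{-b}(1+\epsilon)^a$ binary words of length $a$ with at most $b$ ones. Write $\epsilon^*=\epsilon\log(1/\epsilon)$. For $\epsilon<1/2$ we obtain
\begin{equation}\label{words}
\#\{\mbox{words of length $CN^d$ with at most $C\epsilon N^d$ ones}\}\leq \exp(C\epsilon^*N^d).
\end{equation}

\begin{definition}
Let $A$ be a slope and $0<\gamma\leq1$. Given a window $W$ of radius $L$ and an affine sheet $a$ with linear part $A$, count the patches over $W$ of tilings $T$, of any size, with $|u_T-a|\leq\gamma L$ on $W$. Let $M(A,L,\gamma)$ be the maximum of this number over $W$ and $a$. The local entropy of $A$ is
$$
\ent(A)=\inf_{\gamma}\ \limsup_{L\to\infty}\frac{\log M(A,L,\gamma)}{(2L)^d}.
$$
\end{definition}

Lemma \ref{code} gives $M\leq(CL)^m2^{CL^d}$ for $L\geq1$. Next, translate $A$ generically to an affine sheet $a$ with $a(W)\subset(0,N)^m$ for some $N$, and apply Proposition \ref{round} to $a(W\cap\ZZ^d)$. This gives a tiling within distance $C$ of $a$ on $W$, so $M\geq1$ for large $L$. Hence $0\leq\ent\leq C$. If $\|A'-A\|\leq\gamma\leq1/2$, then $M(A',L,\gamma)\leq M(A,L,2\gamma)$. So $\ent$ is upper semicontinuous, and we can define
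$$
\Ent(u)=\int_Z\ent(Du(z))\,dz\qquad(u\in\Uc).
$$

Gluing will be performed in the following larger class of surfaces.

\begin{definition}
An $\eta$-sheet is a map $w:\RR^d\to\RR^m$ with $\pi w={\rm id}$ such that every point has a neighborhood in which all $z,z'$ satisfy
\begin{equation}\label{eta}
\dist(w(z)-w(z'),\Kc)\leq\eta|z-z'|.
\end{equation}
\end{definition}

\begin{prop}\label{glue}
For every slope $A$ and all $\epsilon,\eta\in(0,1)$, there is $\gamma>0$ with the following property. Let $W$ be a window of radius $L$, let $a$ be an affine sheet with linear part $A$, and let $u,u'$ be sheets within $\gamma L$ of $a$ on $W$. Then there is an $\eta$-sheet which equals $u'$ on $W^\epsilon$, equals $u$ outside $W^{\epsilon/2}$, and is within $\eta L$ of $a$ on $W$.
\end{prop}
\begin{proof}
By scaling and translation we may assume $W=[-1,1]^d$ and $a=A$. Put $P=A(\RR^d)$. The plan is to deform $u$ and $u'$ into one and the same coarse stepped surface.

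Let $\psi:\RR^m\to\RR^m$ act on each coordinate by a continuous nondecreasing function at bounded distance from the identity. For a sheet $u$, the set $\psi(u(\RR^d))$ is separated. The map $\pi\psi u$ is at bounded distance from the identity, so it is onto by Brouwer's theorem. Thus this set is a sheet, which we call $u^\psi$. Comparing $\psi(x)$ with $\psi'(x)$ and using the Lipschitz bound, we find
\begin{equation}\label{move}
\|u^\psi-u^{\psi'}\|_\infty\leq C_0\|\psi-\psi'\|_\infty,\qquad C_0=1+\Lambda\|\pi\|.
\end{equation}

Fix $\delta=\epsilon\eta/(4C_0)$. Choose $b\in\RR^m$, and call the elements of $b_i+\delta\ZZ$ the thresholds for the $i$-th coordinate. For $p\in P$, let $I(p)$ be the set of $i$ for which $p_i$ is a threshold. For almost every $b$, the coordinate projection $P\to\RR^{I(p)}$ is onto for all $p\in P$. Indeed, this only excludes countably many proper affine subspaces. Fix such a $b$.

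For $p\in A(W)$, choose $0<r_p<\delta/4$ such that $p_i$ is farther than $2r_p$ from the thresholds whenever $i\notin I(p)$. Then choose $0<c_p<r_p$ such that every vector in $\RR^{I(p)}$ of norm at most $c_p$ is the projection of a vector in $P$ of norm at most $r_p$. Finitely many of the open balls $B(p,r_p)$ cover $A(W)$. They also cover its closed $\gamma$-neighborhood for some $0<\gamma\leq\eta/2$. Let $c$ be the least of the corresponding $c_p$.

If $t<t+\delta$ are consecutive thresholds for the $i$-th coordinate, let $\psi_i$ equal $t+\delta/2$ on $[t+c,t+\delta-c]$. Interpolate linearly on the remaining intervals. Then $\|\psi-{\rm id}\|_\infty\leq\delta$. We claim that
\begin{equation}\label{collapse}
\psi(y)\in\psi(P)\qquad\mbox{if }\dist(y,A(W))\leq\gamma .
\end{equation}
Let $y$ lie in the ball $B(p,r_p)$ of the cover. Choose $p'\in P$ with $|p'-p|\leq r_p$ such that, for each $i\in I(p)$, the entry $p'_i$ is the point of $[p_i-c,p_i+c]$ nearest to $y_i$. Then $\psi_i(p_i')=\psi_i(y_i)$ for these $i$. For the other $i$, the numbers $p'_i$ and $y_i$ lie in the same interval of constancy. This proves (\ref{collapse}).

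For $z\in W^{\epsilon/4}$ we have $u^\psi(z)=\psi(u(z_0))$ with $|z_0-z|\leq\|\pi\|\delta\leq\epsilon/4$. Hence $z_0\in W$, and (\ref{collapse}) gives $u^\psi(z)=A^\psi(z)$. The same holds for $u'$, so $u^\psi=(u')^\psi$ on $W^{\epsilon/4}$.

Put $\psi^s=(1-s)\,{\rm id}+s\psi$. Define sheets $w_s=u^{\psi^s}$ for $0\leq s\leq1$ and $w_s=(u')^{\psi^{2-s}}$ for $1<s\leq2$. By (\ref{move}) and the last paragraph,
$$
|w_s(z)-w_{s'}(z)|\leq C_0\delta|s-s'|\qquad(z\in W^{\epsilon/4}).
$$
Let $s:\RR^d\to[0,2]$ be $(4/\epsilon)$-Lipschitz, equal to $2$ on $W^\epsilon$ and to $0$ outside $W^{\epsilon/2}$. Set $w(z)=w_{s(z)}(z)$. For $z,z'\in W^{\epsilon/4}$, the vector $w(z)-w(z')$ differs from $w_{s(z)}(z)-w_{s(z)}(z')\in\Kc$ by at most $4C_0\delta\epsilon^{-1}|z-z'|=\eta|z-z'|$. Outside $W^{\epsilon/2}$ we have $w=u$. So $w$ is an $\eta$-sheet. Finally, $|w-A|\leq\gamma+C_0\delta\leq\eta$ on $W$.
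\end{proof}

\begin{prop}\label{correct}
For every totally positive $m\times m$ matrix $g$ there is $\eta>0$ such that $g\,w(\RR^d)$ is a sheet for every $\eta$-sheet $w$.
\end{prop}
\begin{proof}
By (\ref{diminish}), $g$ maps the compact set of unit vectors in $\Kc$ into the interior of $\Kc$. Let $z\neq z'$ satisfy (\ref{eta}), and write $w(z)-w(z')=x+e$ with $x\in\Kc$ and $|e|\leq\eta|z-z'|$. For small $\eta$, the numbers $|x|$, $|\pi x|$ and $|z-z'|$ are comparable, with constants depending only on $\pi$. So if $\eta$ is small in terms of $g$, then $g(x+e)$ lies in $\Kc$, and its norm is comparable to $|z-z'|$.

Let $D$ be a positive diagonal matrix. Since $D\Kc=\Kc$, Proposition \ref{cone}(a) shows that $f_D=\pi Dg\,w:\RR^d\to\RR^d$ is locally bi-Lipschitz, with the same constants everywhere. By invariance of domain it is a local homeomorphism. Lifts of a segment have bounded length, so all segments can be lifted. Hence $f_D$ is a covering map, and therefore a homeomorphism (cf.~\cite{J}). As every $f_D$ is injective, $g\,w(\RR^d)$ is separated by Proposition \ref{cone}(b). As $f_D$ is onto for $D={\rm id}$, it is a sheet.
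\end{proof}

We come to the main theorem. Put $\Tc_N(u,\alpha)=\{T\in\Tc_N:\|\hat u_T-u\|_\infty<\alpha\}$.

\begin{theorem}\label{main}
Let $2\leq d<m$. For every shape $u$,
$$
\lim_{\alpha\downarrow0}\liminf_{N\to\infty}\frac{\log|\Tc_N(u,\alpha)|}{N^d}
=\lim_{\alpha\downarrow0}\limsup_{N\to\infty}\frac{\log|\Tc_N(u,\alpha)|}{N^d}
=\Ent(u).
$$
\end{theorem}
\begin{proof}
Extend $u$ to a sheet and fix a small $\epsilon>0$. Suppose that a number $\gamma(A)\in(0,\epsilon]$ is given for every slope $A$. Almost every point of $Z$ is a point of differentiability of $u$ and a Lebesgue point of $\ent(Du)$. Vitali's covering theorem therefore gives finitely many disjoint windows $W_c\subset Z$ of radii $\rho_c\leq1$, and affine sheets $a_c$ with linear parts $A_c$, such that
\begin{equation}\label{vitali1}
|u-a_c|\leq\tfrac12\gamma(A_c)\rho_c\ \mbox{ on }W_c,\qquad \Big|Z\setminus\bigcup_c W_c\Big|\leq\epsilon,
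\end{equation}
\begin{equation}\label{vitali2}
\Big|\sum_c\ent(A_c)|W_c|-\Ent(u)\Big|\leq C\epsilon .
\end{equation}
We use this with two different choices of $\gamma$.

\smallskip
\emph{Upper bound.} Choose $\gamma(A)$ such that the upper limit in the definition of $\ent(A)$ is less than $\ent(A)+\epsilon$. Let $\alpha=\min_c\gamma(A_c)\rho_c/2$, and let $N$ be large. For $T\in\Tc_N(u,\alpha)$, there are at most $M(A_c,N\rho_c,\gamma(A_c))$ possible patches over $NW_c$. The vertex set of $T$ is connected and contains $0$. It differs from the union of these patches in at most $C\epsilon N^d$ points, and it determines $T$ by Proposition \ref{vertices}. Lemma \ref{code}, (\ref{words}) and (\ref{vitali2}) give
$$
\log|\Tc_N(u,\alpha)|\leq(\Ent(u)+C\epsilon^*)N^d .
$$

\smallskip
\emph{Lower bound, choice of patches.} Fix a totally positive $g$ with $\|g-{\rm id}\|\leq\epsilon$, for instance $g_{ij}=e^{-\lambda(i-j)^2}$ with $\lambda$ large. Take $\eta\leq\epsilon$ from Proposition \ref{correct}, and then $\gamma(A)\leq\epsilon$ from Proposition \ref{glue}.

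By the definition of $\ent$, for each $c$ we can find a window $V_c$ of arbitrarily large radius $L_c$, an affine sheet $a'_c$ with linear part $A_c$, and a finite set $\Pc_c$ of tilings with the following properties. The members of $\Pc_c$ have distinct patches over $V_c$, they are within $\gamma(A_c)L_c$ of $a_c'$ on $V_c$, and
$$
\log|\Pc_c|\geq(\ent(A_c)-\epsilon)|V_c| .
$$
We require $\epsilon L_c\geq\|\pi\|$ and $\log L_c\leq\epsilon L_c^d$. These data stay fixed while $N\to\infty$.

\smallskip
\emph{Gluing.} Put $N_0=(1-10\epsilon)N$, and start with the sheet $N_0u(\cdot/N_0)$. Apply Proposition \ref{glue} in each window $N_0W_c$, so that the new surface equals the affine sheet $a_c^N=N_0a_c(\cdot/N_0)$ on $(N_0W_c)^\epsilon$. Fill this smaller window, up to volume $O(N^{d-1})$, with translates of $V_c$ having disjoint interiors. We call them \emph{slots}. For each slot there is a vector $\tau\in\RR^m$ which translates the part of $a'_c$ over $V_c$ onto the part of $a_c^N$ over the slot.

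Let $\Omega$ be the set of all ways to assign to each slot a member of the corresponding $\Pc_c$. By (\ref{vitali2}), for large $N$,
\begin{equation}\label{omega}
\log|\Omega|\geq(\Ent(u)-C\epsilon)N^d .
\end{equation}
Given $\omega\in\Omega$, apply Proposition \ref{glue} in every slot, with $a_c^N$ outside and the assigned tiling, translated by $\tau$, inside. Each change takes place in a compact subset of the interior of its slot. Since (\ref{eta}) is a local condition, the result is an $\eta$-sheet $w_\omega$. For large $N$,
\begin{equation}\label{near}
|w_\omega-N_0u(\cdot/N_0)|\leq3\epsilon N .
\end{equation}
Let $Y_\omega$ consist of the points $w_\omega(z)$ with $z\in\ZZ^d\cap N_0Z$ and, for every slot, of the points $\tau+v$, where $v$ is a vertex of the assigned tiling with $\pi v\in V_c^\epsilon$. Then $Y_\omega\subset w_\omega(N_0Z)$ and $|Y_\omega|\leq CN^d$.

\smallskip
\emph{Rounding.} For $\theta\in[0,1]^m$, put
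$$
\Phi(x)=gx+5\epsilon N\one+\theta .
$$
By Proposition \ref{correct}, $\Phi(w_\omega(\RR^d))$ is a sheet. By (\ref{near}), $\Phi(Y_\omega)\subset(0,N)^m$ for large $N$. Call $y$ \emph{safe} if all coordinates of $\Phi(y)$ are farther than $(\Lambda+2)\epsilon$ from $\ZZ$. For uniformly random $\theta$, a given point is unsafe with probability at most $C\epsilon$. By Markov's inequality we can fix $\theta$ and a set $\Omega'\subset\Omega$ with $|\Omega'|\geq|\Omega|/2$ such that, for all $\omega\in\Omega'$, the set $Y_\omega$ has at most $C\epsilon N^d$ unsafe points and no point of $\Phi(Y_\omega)$ has an integer coordinate.

For $\omega\in\Omega'$, Proposition \ref{round} gives $T_\omega\in\Tc_N$ containing $\lceil\Phi(y)\rceil$ for all $y\in Y_\omega$. Thus, for each $z\in\ZZ^d\cap N_0Z$, some vertex of $T_\omega$ lies within $C\epsilon N$ of $Nu(z/N)$. As shapes are $\Lambda$-Lipschitz, $T_\omega\in\Tc_N(u,C\epsilon)$.

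\smallskip
\emph{Recovering the patches.} Suppose that $T_\omega=T_{\omega'}$ with $\omega,\omega'\in\Omega'$. Consider one slot, to which they assign $T,T'\in\Pc_c$. We claim that $T'$ contains every vertex $v$ of $T$ such that $\pi v\in V_c^{2\epsilon}$ and $\tau+v$ is safe.

Assume that $x=u_{T'}(\pi v)$ differs from $v$. By Proposition \ref{cone}(a), the vector $x-v$ alternates on a set $J$ of $d+1$ indices, with $|x_j-v_j|\geq|x-v|/\Lambda$ on $J$. Rounding $x$ and $v$ apart fixes $v$ and gives a vertex $v'$ of $T'$. We have $\pi v'\in V_c^\epsilon$, so $\tau+v'\in Y_{\omega'}$. The integer vector $e=v'-v$ alternates on $J$, and (\ref{apart}) gives
$$
|e|\leq|x-v|+2\leq(\Lambda+2)|e_j|\qquad(j\in J).
$$
Hence, for $j\in J$, the entry $(ge)_j$ has the sign of $e_j$ and modulus at least $1-(\Lambda+2)\epsilon$. Since $\tau+v$ is safe, the vector
$$
\lceil\Phi(\tau+v')\rceil-\lceil\Phi(\tau+v)\rceil
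$$
also alternates on $J$. But it is a difference of two points of the separated set $T_\omega=T_{\omega'}$. This contradiction proves the claim.

The claim also holds with $T$ and $T'$ exchanged. A patch over $V_c$ has at most $C\epsilon L_c^d$ points which do not lie over $V_c^{2\epsilon}$. So, summed over all slots, the patches of $\omega$ and $\omega'$ differ in at most $C\epsilon N^d$ points. Fix $\omega$ and apply Lemma \ref{code} in each slot. There are at most $(CL_c)^m$ choices for the initial point in a slot, and hence at most $\exp(C\epsilon N^d)$ in total. By (\ref{words}), at most $\exp(C\epsilon^*N^d)$ elements $\omega'\in\Omega'$ satisfy $T_{\omega'}=T_\omega$. Together with (\ref{omega}), this gives
$$
\log|\Tc_N(u,C\epsilon)|\geq(\Ent(u)-C\epsilon^*)N^d
$$
for all large $N$. Letting $\epsilon\downarrow0$ in the two bounds proves the theorem.
\end{proof}

\begin{remark}
{\rm The definition of $\ent$ involves only an upper limit. The proof takes patches from one favorable scale and reproduces them at every large scale. This is what forces the upper and the lower limit to agree.}
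\end{remark}

\begin{remark}
{\rm Proposition \ref{correct} depends on the cyclic position of the generators. Our argument does not cover other zonotopes in dimension $d\geq3$, such as the one underlying icosahedral tilings.}
\end{remark}

\section{Specializing the Main Theorem}\label{Specializing}
We now pass from the neighborhood of one shape to the set of all tilings.

\begin{coro}\label{entropy}
The limit
$$
h_{d,m}=\lim_{N\to\infty}\frac{\log|\Tc_N|}{N^d}
$$
exists and equals $\max_{u\in\Uc}\Ent(u)$.
\end{coro}
\begin{proof}
If $\|u'-u\|_\infty<\alpha$, then $\Tc_N(u',\alpha)\subset\Tc_N(u,2\alpha)$. So Theorem \ref{main} shows that $\Ent$ is upper semicontinuous, and it attains its maximum on the compact set $\Uc$. The theorem, applied to a maximizer, gives the lower bound. For the upper bound, let $\epsilon>0$. Cover $\Uc$ by finitely many balls, each of which contains $\hat u_T$ for at most $\exp((\max\Ent+\epsilon)N^d)$ tilings $T\in\Tc_N$ when $N$ is large.
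\end{proof}

\begin{coro}
For $T$ uniformly distributed in $\Tc_N$, the random shapes $\hat u_T$ satisfy a large deviation principle with speed $N^d$ and rate function $h_{d,m}-\Ent$. In particular, their distance from the set of maximizers of $\Ent$ tends to zero in probability.
\end{coro}
\begin{proof}
Theorem \ref{main} gives the lower bound for open sets. The covering argument of the preceding proof gives the upper bound for closed sets.
\end{proof}

\section{Application to Signotopes}\label{Application}
It remains to compare $s_{d+1}(mN)$ with $|\Tc_N|$. We show that the map $\sigma\mapsto\kappa(T_\sigma)$ loses little information when $m$ is large. The words used in the proof extend Felsner's encoding of pseudoline arrangements \cite{F}. Put
$$
\epsilon_{d,m}=\frac{d^2\log m+d}{(d-1)!\,m}.
$$

\begin{prop}\label{fiber}
For $n=mN$ we have $|\Tc_N|\leq s_{d+1}(n)\leq|\Tc_N|\exp(\epsilon_{d,m}n^d)$.
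\end{prop}
\begin{proof}
Given $T\in\Tc_N$, apply Proposition \ref{round} to its vertex set translated by $-\frac12\one$. By Proposition \ref{vertices}, the resulting signotope satisfies $\kappa(T_\sigma)=T$. This proves the first inequality.

Call a subset of $[n]$ \emph{transversal} if $\beta$ is injective on it. Let $\sigma$ have the admissible order $\prec$. For each $(d-1)$-set $R$, run through the sets $R\cup j$ in the order $\prec$. Write down a star if $R\cup j$ is transversal, and the number $p_R(j)\in\{0,\dots,d-1\}$ otherwise. These words have total length $a=d\binom nd\leq n^d/(d-1)!$. Two random distinct elements of $[n]$ have the same image under $\beta$ with probability at most $1/m$. So at most $d^2a/m$ letters are not stars. Giving each such letter the weight $1/m$, we see that the number of possible systems of words is at most
$$
m^{d^2a/m}(1+d/m)^a\leq\exp(\epsilon_{d,m}n^d).
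$$

It therefore suffices to show that $\sigma=\sigma'$ if the two signotopes have the same words and $\kappa(T_\sigma)=\kappa(T_{\sigma'})$. Suppose that their admissible orders $\prec$ and $\prec'$ agree on a common initial segment $U$, and let $I$ be the next set for $\prec$. For $i\in I$, define $i'$ as follows: with $R=I\setminus i$, the set $R\cup i'$ is the $\prec'$-first $d$-set which contains $R$ and is not in $U$.

We will prove that $i'=i$ for all $i\in I$. Then $I$ can be moved forward in $\prec'$ to the place directly after $U$ without passing any set that shares $d-1$ elements with it. The new order is again admissible for $\sigma'$. By induction the two orders can be made equal, and (\ref{order}) gives $\sigma=\sigma'$.

First we show that $p_R(i)=p_R(i')$. The sets $R\cup i$ and $R\cup i'$ correspond to the same position in the word of $R$, so we may assume that both are transversal. By the proof of Proposition \ref{contract}, the cubes $T_\sigma(R\cup i)$ and $T_{\sigma'}(R\cup i')$ extend from the same face $F_U(R)$. Hence the tiling $\kappa(T_\sigma)$ contains two points with difference
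$$
(-1)^{p_R(i)}e_{\beta(i)}-(-1)^{p_R(i')}e_{\beta(i')}+\sum_{j\in R}\pm e_{\beta(j)},
$$
for every choice of the signs. Suppose that $k=|p_R(i)-p_R(i')|$ is positive. Then the $d+1$ indices in this sum are distinct, and exactly $k$ of them lie between $\beta(i)$ and $\beta(i')$. The first two coefficients have the product $(-1)^{k+1}$. So the signs can be chosen to make the vector alternate, which contradicts Proposition \ref{balanced}.

Now suppose that $i'\neq i$ for some $i$, and put $J=I\cup i'$. By the previous paragraph, $i$ and $i'$ are neighbors in $J$. We have $I\prec J\setminus i$ and $J\setminus i\prec' I$. By (\ref{order}), the two orders are opposite on the $d$-subsets of $J$. Since $U$ is initial for both and omits $I$, it contains none of these subsets. Thus $I$ is the $\prec$-first and the $\prec'$-last of them. It follows that $i'$ is the smallest or the largest element of $J$. Hence $i$ is the smallest or the largest element of $I$.

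For every other $j\in I$, the set $J\setminus j$ contains $I\setminus j$, is not in $U$, and precedes $I$ for $\prec'$. So $j'\neq j$ as well, and the same conclusions apply to $j$. This is impossible for $d\geq3$. For $d=2$, we obtain $I=\{i,j\}$ with $i'<i<j<j'$, after renaming if necessary. Then
$$
\{i',i\}\prec'\{i',j\}\prec'\{j,j'\}\prec'\{i,j'\}\prec'\{i',i\}.
$$
The first and third relations hold since $I$ is $\prec'$-last in $I\cup i'$ and in $I\cup j'$. The other two hold by the definitions of $i'$ and $j'$. This cycle is the desired contradiction.
\end{proof}

We can now answer Question (Q).

\begin{theorem}\label{growth}
For every $r\geq3$, the limit
$$
c_r=\lim_{n\to\infty}\frac{\log s_r(n)}{n^{r-1}}
$$
exists and is positive and finite. With $d=r-1$, it satisfies
$$
\frac{h_{d,m}}{m^d}\leq c_r\leq\frac{h_{d,m}}{m^d}+\epsilon_{d,m}\qquad\mbox{for all }m>d.
$$
In particular, $c_r=\sup_m h_{d,m}/m^d=\lim_{m\to\infty}h_{d,m}/m^d$.
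\end{theorem}
\begin{proof}
A signotope on $[n]$ extends to $[n+1]$ by giving the value $0$ to all sets containing $n+1$. So $s_r(n)$ is nondecreasing in $n$. The lower and upper limits of $n^{-d}\log s_r(n)$ can therefore be computed along the multiples of $m$. By Corollary \ref{entropy} and Proposition \ref{fiber}, both lie between $h_{d,m}/m^d$ and $h_{d,m}/m^d+\epsilon_{d,m}$. Since $\epsilon_{d,m}\to0$ as $m\to\infty$, they are equal. Positivity follows from the lower bound in \cite{B}.
\end{proof}

\begin{remark}
{\rm Theorem \ref{growth} characterizes $c_r$ by variational problems, but it does not give its numerical value. We also make no claim about the uniqueness of the maximizer in Corollary \ref{entropy}.}
\end{remark}

\appendix

\section{Rounding a Sheet to a Signotope}\label{Rounding}
Here we prove Proposition \ref{round}. The idea is to cut the sheet by slightly tilted copies of the hyperplanes $x_i=0,\dots,N-1$ and to read off a signotope from the resulting arrangement.

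Let $u$ be the sheet and $n=mN$. For $x\in\RR^n$, let $\chi(x)\in\{0,1\}^n$ be the indicator vector of the positive coordinates. Put $b^0_j=j-1-(\beta(j)-1)N$. On each fiber of $\beta$, these numbers run through $0,\dots,N-1$. For $y\in Y$, the vector $\kappa^Ty-b^0$ has no zero entry, and $\kappa\chi(\kappa^Ty-b^0)=\lceil y\rceil$.

The $n\times m$ matrices
$$
G_{ji}=\exp\left(-\lambda(\beta(j)+j/\lambda-i)^2\right)
$$
are totally positive and tend to $\kappa^T$ as $\lambda\to\infty$. Fix $\lambda$ so large, and $b$ so close to $b^0$, that
\begin{equation}\label{ceiling}
\kappa\chi(Gy-b)=\lceil y\rceil\qquad(y\in Y).
\end{equation}
Put $\Sigma=Gu(\RR^d)-b$. A Lipschitz image of $\RR^d$ in $\RR^{d+1}$ is a null set. So we can choose $b$ such that no point of $\Sigma$ has $d+1$ zero coordinates.

By (\ref{diminish}), we have $\var^+(Gx)\leq d-1$ for $0\neq x\in\Kc$. In particular, $Gx$ has at most $d-1$ zeros. Let $I\subset[n]$ be a $d$-set. By compactness, $z\mapsto(Gu(z)-b)_I$ is bi-Lipschitz. Its image is closed, and it is open by invariance of domain. So the coordinate projection $\Sigma\to\RR^I$ is a homeomorphism. Let $x(I)$ be the unique point of $\Sigma$ which vanishes on $I$.

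For a $(d-1)$-set $R$, the points of $\Sigma$ which vanish on $R$ form a curve. Every coordinate $x_j$ with $j\notin R$ maps this curve homeomorphically onto $\RR$. A nonzero difference $e$ of two points of the curve vanishes exactly on $R$ and has $\var^+(e)\leq d-1$. This forces all numbers $(-1)^{p_R(j)}e_j$ with $j\notin R$ to have the same sign. Otherwise, the zeros could be given signs that make $e$ alternate on some set $R\cup\{i,j\}$. Orient the curve so that all functions $(-1)^{p_R(j)}x_j$ increase. Write $j<_Ri$ if it reaches $x(R\cup j)$ before $x(R\cup i)$. Then
\begin{equation}\label{cross}
\chi_j(x(R\cup i))\equiv p_R(j)+1_{\{j<_Ri\}}\pmod 2
\end{equation}
for distinct $i,j\notin R$.

For a $(d+1)$-set $J$ and $j\in J$, define $\sigma(J)\in\{0,1\}$ by
\begin{equation}\label{sigma}
\sigma(J)\equiv\chi_j(x(J\setminus j))+p_{J\setminus j}(j)\pmod 2.
\end{equation}
Let $i<j$ be elements of $J$ and $R=J\setminus\{i,j\}$. By (\ref{cross}), using either $i$ or $j$ in (\ref{sigma}) gives the value $1_{\{j<_Ri\}}$. So $\sigma$ is well defined. Next, let $i<j<k$ be elements of a $(d+2)$-set $K$, and put $R=K\setminus\{i,j,k\}$. Then
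$$
\sigma(K\setminus i)=1_{\{k<_Rj\}},\qquad\sigma(K\setminus j)=1_{\{k<_Ri\}},\qquad\sigma(K\setminus k)=1_{\{j<_Ri\}}.
$$
If the first and the third value agree, the second agrees with them by transitivity. Hence $\sigma$ is a signotope.

The set $\chi(\Sigma)$ is separated, because $\Sigma$ is. Near $x(I)$, the coordinates in $I$ take all sign patterns on $\Sigma$, while the other coordinates keep their signs. By (\ref{sigma}), $\chi(\Sigma)$ therefore contains all vertices of $T_\sigma(I)$. Proposition \ref{vertices}, applied in $\RR^n$ to the tiling $T_\sigma$ and to cubes of dimension zero, shows that $\chi(\Sigma)\subset T_\sigma$. Now (\ref{ceiling}) gives $\lceil y\rceil\in\kappa(T_\sigma)$ for all $y\in Y$. \hfill\qedsymbol

\end{document}
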